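\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\dd}{\mathrm d}
\newcommand{\ve}{\varepsilon}
\newcommand{\lc}{\operatorname{lc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\hL}{\widehat\Lambda}
\newcommand{\hU}{\widehat U}
\newcommand{\hd}{\widehat\delta}
\newcommand{\hth}{\widehat\theta}

\begin{document}
\title[Betti numbers of moduli of plane sheaves]
{The conifold point and Betti numbers of moduli of plane sheaves}
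\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14D20; Secondary 14N35, 14J33, 60F05}

\begin{abstract}
We determine the asymptotic shape of the cohomology of the moduli space of
stable one-dimensional sheaves of degree $d$ on the projective plane. As
$d\to\infty$, the Betti numbers concentrate in a window of width $d\log d$
about the middle degree, where they follow the logistic distribution. Every
moment is given, with a power saving in the error, by a Hankel integral built
from the Stirling series of the Gamma function. We also prove in every genus
the growth law for the Gromov--Witten and Gopakumar--Vafa invariants of local
$\PP^2$ that was predicted in \cite{BCOV,KZ}. The proofs use the comparison
theorem of \cite{BFGW} and the conifold gap theorem of \cite{Br}.
\end{abstract}

\maketitle

\section*{Introduction}

Let $M_d$ be the moduli space of stable sheaves on $\PP^2$ with Hilbert
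polynomial $dm+1$. It is a smooth projective variety of dimension $d^2+1$
\cite{LeP}, which compactifies the relative Jacobian of plane curves of degree
$d$. It is thus a projective analogue of the Hitchin system. Its Euler numbers
$3,6,27,192,1695,17064,\dots$ are, up to sign, the genus $0$ Gopakumar--Vafa
invariants of the Calabi--Yau threefold $K_{\PP^2}$, and its Betti numbers
refine these invariants.

For each given $d$ the Betti numbers can be computed, by wall-crossing in low
degree \cite{CC} and by Bousseau's scattering diagram in general \cite{Bo1}.
For large $d$ they are described by product formulas within a distance $O(d)$
of the two ends of the cohomology \cite{Y,PS}. That range carries an
exponentially small part of the total. Hausel and Rodriguez-Villegas
\cite{HRV} raised the problem of finding the limit shape of the Betti numbers
of large moduli spaces, in the setting of quiver varieties and Hitchin systems.
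For $M_d$, as far as we know, neither the shape nor the width of the bulk of
the cohomology has been determined.

Mirror symmetry makes a prediction about the total size. Candelas, de la Ossa,
Green and Parkes \cite{COGP} observed that the growth of the number of rational
curves is controlled by the conifold point of the mirror family. Bershadsky,
Cecotti, Ooguri and Vafa \cite{BCOV} extended the argument and predicted that
the genus $g$ invariants grow like $d^{2g-3}(\log d)^{2g-2}e^{t_0d}$. The case
of $K_{\PP^2}$, where $t_0=2.9075\ldots$, was considered by Klemm and Zaslow
\cite{KZ}. The prediction rests on the expected form of the pole of the genus
$g$ potential at the conifold point. For $K_{\PP^2}$ this form was recently
established by Brini \cite{Br}.

Here we solve the limit shape problem for $M_d$. The first main result
(Theorem~\ref{main1}) says that the even Betti numbers, centered at
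$c_d=(d^2+1)/2$ and viewed at the scale $s_d=3d\log d/(4\pi^2)$, converge to
the logistic distribution. In particular the limit is not Gaussian. If
$(j-c_d)/s_d$ tends to a real number $y\ne0$, then
\[
  b_{2j}(M_d)\sim\frac{4\pi^4}{27}\,
  \frac{e^{t_0d}}{d^4(\log d)^3\cosh^2(y/2)}.
\]
The same analysis proves the predicted growth law for $K_{\PP^2}$ in every
genus, with its constant (Theorem~\ref{growth}).

The corrections to this limit are only logarithmically small, and it cannot be
seen in the existing tables. The second main result (Theorem~\ref{main2}) sums
all of these corrections. It gives every moment of the Betti numbers with
relative error $O(d^{-1+\ve})$, and it is accurate already for $d=6$.

The argument runs as follows. We write a coefficient of a generating function
as a residue in the parameter of the mirror curve. In \S\ref{sec:hankel} we
show that the contour can be moved so that only a neighbourhood of the conifold
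point contributes. The generating functions of the moments are related to the
Gromov--Witten potentials by a formula of Bousseau, Fan, Guo and Wu
\cite{BFGW}, whose coefficients are quasimodular forms. At the conifold point
this nonlinear formula becomes linear to leading order, and in
\S\ref{sec:compare} we invert it. The limit law follows in \S\ref{sec:limit}.
In \S\ref{sec:gamma} we solve the holomorphic anomaly equation near the
conifold point by a Legendre transform, which gives the second main result.

Several of these steps have precedents. The contour argument is a form of
singularity analysis \cite{FO}, and the singularities of mirror maps were
studied in \cite{KR}. The pole coefficients found in \S\ref{sec:compare}, and
the Gamma function that they produce, were expected in the physics literature
\cite{KW,HK,ACDKV} and in \cite{BFGW}. Solving an anomaly equation by an
integral transform goes back to \cite{BCOV,ABK}. The geometric results that we
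use without proof are all stated in \S\ref{sec:back}.

\tableofcontents

\section{Background}\label{sec:back}

All varieties are defined over $\C$. The coefficient of $x^d$ in a power series
$G$ is written $[G]_{x^d}$. Let $B_{2g}$ be the Bernoulli numbers, and put
\[
 \beta(u):=\frac{u/2}{\sinh(u/2)}=\sum_{g\ge0}\beta_gu^{2g},\qquad
 f_g:=\frac{(2g-1)B_{2g}}{(2g)!}.
\]
Then $\beta_g=(2^{1-2g}-1)B_{2g}/(2g)!$, so all $\beta_g$ and $f_g$ are
nonzero. Differentiating the expansion of $\frac12\coth(u/2)$ gives
\begin{equation}\label{fbeta}
 \sum_{g\ge0}f_gu^{2g}=-\beta(u)^2.
\end{equation}
Implied constants may depend on the genus $g$ and on $\ve>0$, but never on $d$.

\subsection{Moduli of one-dimensional sheaves}

The odd cohomology of $M_d$ vanishes \cite{Ma}. With $c_d=(d^2+1)/2$ we put
\[
 p_d(\hbar):=\sum_jb_{2j}(M_d)\,e^{i\hbar(j-c_d)}
 =\sum_{g\ge0}p_{g,d}\,\hbar^{2g}.
\]
Odd powers of $\hbar$ are absent by Poincar\'e duality, and
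\begin{equation}\label{moment}
 p_{g,d}=\frac{(-1)^g}{(2g)!}\sum_jb_{2j}(M_d)\,(j-c_d)^{2g}.
\end{equation}
In particular $p_{0,d}$ is the Euler number $e(M_d)$. The
\emph{Nekrasov--Shatashvili potentials} $W_g$ are defined by
\begin{multline}\label{defW}
 \sum_{g\ge0}W_g\hbar^{2g}:=-\frac{(\log Q)^3}{18}+\frac{\hbar^2\log Q}{24}\\
 +\sum_{d,k\ge1}\frac{(-1)^{d-1}}{k^3}\,\frac{k\hbar/2}{\sin(k\hbar/2)}\,
 p_d(k\hbar)\,Q^{kd}.
\end{multline}
By Bousseau's correspondence \cite{Bo2} and the $\chi$-independence theorem of
Maulik and Shen \cite{MS}, $(-1)^gW_g$ is the genus $g$ potential
$F_g^{\PP^2/E}$ of $\PP^2$ relative to a smooth cubic $E$. We will quote the
results of \cite{BFGW} on $F_g^{\PP^2/E}$ as results on $W_g$.

\subsection{Gromov--Witten invariants and the mirror map}

Let $N_{g,d}$ be the Gromov--Witten invariants of $K_{\PP^2}$. The potentials
$F_g$ and the Gopakumar--Vafa invariants $n_{g,d}$ are defined by
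\begin{gather}
 \sum_{g\ge0}F_g\hbar^{2g}:=-\frac{(\log Q)^3}{18}-\frac{\hbar^2\log Q}{12}
 +\sum_{g\ge0,\,d\ge1}N_{g,d}\,\hbar^{2g}Q^d,\notag\\
 \sum_{g\ge0,\,d\ge1}N_{g,d}\,\hbar^{2g-2}Q^d=
 \sum_{g\ge0}\sum_{d,k\ge1}\frac{n_{g,d}}k
 \Big(2\sin\frac{k\hbar}2\Big)^{2g-2}Q^{kd}.\label{GV}
\end{gather}
Put $x:=-Q$. The mirror map is the change of variable
\begin{equation}\label{mirror}
 x=\frac z{27}\exp\Big(\int_0^z(I(w)-1)\frac{\dd w}w\Big),\qquad
 I(z):={}_2F_1\big(\tfrac13,\tfrac23;1;z\big).
\end{equation}
The conifold point is $z=1$. There $x=e^{-t_0}$, where
\[
 t_0:=\log27-\sum_{n\ge1}\frac{(3n)!}{n\,27^n\,n!^3}=2.9075\ldots
\]
We write
\[
 \vartheta:=z\frac{\dd}{\dd z},\qquad
 \theta:=Q\frac{\dd}{\dd Q}=\frac1I\,\vartheta,\qquad
 \Delta:=1-z,\qquad U:=\Delta\,\frac{\vartheta I}{I}.
\]
The hypergeometric equation $\Delta\vartheta^2I=z\vartheta I+\frac29zI$ becomes
\begin{equation}\label{riccati}
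 \Delta\,\vartheta U=\tfrac29z\Delta-U^2.
\end{equation}
Gauss's connection formula says that, near $z=1$,
\begin{equation}\label{gauss}
 I(z)=\frac{\sqrt3}{2\pi}\,I(\Delta)\log\frac{27}\Delta+\Delta\,h(\Delta),
\end{equation}
with $h$ holomorphic at $0$. Thus $U\sim1/\log(1/\Delta)$ as $z\uparrow1$. It
follows that $\Delta$ and $U$ are algebraically independent.

\subsection{Known results on the potentials}

In genus $0$ and $1$ we have $F_0=W_0$ and
\begin{equation}\label{low}
 \theta^3F_0=-\frac1{3\Delta I^3},\qquad
 \theta F_1=\frac{2z-1-6U}{12\Delta I},\qquad
 \theta W_1=\frac1{24\Delta I};
\end{equation}
see \cite{BFGW} and the references there. The functions $q$, $I_{11}$, $X$, $S$
of that paper are our $-z/27$, $I$, $1/\Delta$, $(U-z/3)/\Delta$.

\begin{Theorem}[\cite{LP,CI,BFGW}]\label{finite}
For $g\ge2$, both $F_g$ and $W_g$ lie in $\Delta^{2-2g}\,\Q[\Delta,U]$.
Moreover
\begin{equation}\label{HAE}
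 \frac{\partial W_g}{\partial U}=\frac{3I^2}2\sum_{h=1}^{g-1}
 \theta W_h\cdot\theta W_{g-h}.
\end{equation}
\end{Theorem}

The conifold potential is obtained from $F_g$ by replacing $U$ with
$\Delta\,\vartheta\log I(1-z)$, which is $O(\Delta)$. The gap theorem gives its
polar part in the flat coordinate $\Delta+O(\Delta^2)$. We need only the
leading coefficient.

\begin{Theorem}[\cite{Br}]\label{gap}
Let $g\ge2$ and write $F_g=\Delta^{2-2g}P_g(\Delta,U)$. Then
\[
 P_g(0,0)=\frac{3^{g-1}B_{2g}}{2g(2g-2)}.
\]
\end{Theorem}

Let $\omega$ be the class of a point on $E$. For $n\ge1$ and nonnegative
integers $\mathbf k=(k_1,\dots,k_n)$ with $\sum k_j=2h-2$, let
\[
 E_{h,\mathbf k}(\tilde q):=\sum_{m\ge0}
 \big\langle\tau_{k_1}(\omega)\cdots\tau_{k_n}(\omega)\big\rangle^E_{h,m}\,
 \tilde q^{\,m}
\]
be the series of connected genus $h$ Gromov--Witten invariants of $E$. By
\cite{OP} it is a quasimodular form for $SL_2(\mathbb Z)$ of weight
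$\sum(k_j+2)$, and
\begin{equation}\label{Ezero}
 E_{h,\mathbf k}(0)=\beta_h\ \text{ if }n=1,\qquad
 E_{h,\mathbf k}(0)=0\ \text{ if }n\ge2.
\end{equation}

\begin{Theorem}[\cite{BFGW}]\label{locrel}
Put $\tilde q:=-\exp(-9\theta^2W_0)=x^3+O(x^4)$. For $g\ge2$ we have, up to an
additive constant,
\[
 F_g=W_g+\sum_{n\ge1}\ \sum_{h,\,(k_j,g_j)}\frac{(-1)^{h-1+n}}{n!}\,
 E_{h,\mathbf k}(\tilde q)\prod_{j=1}^n(3\theta)^{k_j+2}W_{g_j}.
\]
The inner sum runs over $h\ge1$ and over $n$-tuples of pairs of nonnegative
integers $(k_j,g_j)\ne(0,0)$ with $\sum k_j=2h-2$ and $h+\sum g_j=g$.
\end{Theorem}

For each $g$ the sum has finitely many terms.

\section{Computation of coefficients in terms of Hankel integrals}
\label{sec:hankel}

In this section we estimate the coefficients, in the variable $x$, of the
functions that occur in Theorem~\ref{finite} and of their derivatives.

\begin{Notation}
Put $a:=\Delta/\sqrt3$, $\Lambda:=\sqrt3\,I$ and $\delta:=-t_0-\log x$. The
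real part of $\delta$ is single-valued, and near $z=1$ we take the branch with
$\delta(1)=0$. On the $a$-plane cut along the negative real axis we define
\[
 \hL:=\frac3{2\pi}\log\frac{9\sqrt3}a,\qquad
 \hU:=\frac3{2\pi\hL},\qquad
 \hd:=\frac{3a}{2\pi}\Big(\log\frac{9\sqrt3}a+1\Big).
\]
Then $\dd\hd=\hL\,\dd a$. We put $\hth:=-\dd/\dd\hd=-\hL^{-1}\dd/\dd a$ and
$\lambda_d:=\frac3{2\pi}\log d$.

Let $\cH$ be a path in the cut disc $|a|\le2\pi/3$ which starts at $-2\pi/3$ on
the lower edge, passes counterclockwise around $0$, and ends at $-2\pi/3$ on
the upper edge.
\end{Notation}

\begin{Definition}
For $n\ge0$ and $k\ge1$ let $\cR_{n,k}:=\Lambda^{-n}a^{-k}\,\R[\Delta,U]$. The
\emph{model} and the \emph{leading coefficient} of
$G=\Lambda^{-n}a^{-k}P(\Delta,U)$, as an element of $\cR_{n,k}$, are
\[
 \widehat G:=\hL^{-n}a^{-k}P(0,\hU),\qquad \lc(G):=P(0,0).
\]
\end{Definition}

Elements of $\cR_{n,k}$ are holomorphic at $z=0$, so they are power series in
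$x$.

\begin{Proposition}\label{coef}
Let $G\in\cR_{n,k}$ and $\ve>0$. As $d\to\infty$,
\begin{align}
 e^{-t_0d}\,[G]_{x^d}&=\frac1{2\pi i}\int_{\cH}e^{d\hd}\,\widehat G\,\dd\hd
 +O(d^{k-2+\ve})\label{coef1}\\
 &=\frac{d^{k-1}\lambda_d^{k-n}}{(k-1)!}\,\big(\lc(G)+o(1)\big).\label{coef2}
\end{align}
\end{Proposition}

\subsection{The mirror map on the cut plane}

The functions $I$ and $x$ are holomorphic on $\Omega:=\C\setminus[1,\infty)$,
and they continue analytically to both edges of $(1,\infty)$. The only zero of
$x$ is the simple zero at $z=0$.

\begin{Lemma}\label{slit}
\textup{(1)} We have $\re I>0$ on $\Omega$ and on both edges of $(1,\infty)$.

\textup{(2)} As $a\to0$ with $|\arg a|\le\pi$,
\[
 \Lambda=\hL\,(1+O(a)),\qquad U=\hU+O(a),\qquad \delta=\hd+O(a^2\log a).
\]

\textup{(3)} There are $\rho>1$ and $c>0$ such that $\re\delta\le-c|a|$ on both
edges of $[1,\rho]$ and on the circle $|z|=\rho$.
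\end{Lemma}

\begin{proof}
(1) Euler's integral is
\[
 I(z)=\frac{\sqrt3}{2\pi}\int_0^1s^{-1/3}(1-s)^{-2/3}(1-sz)^{-1/3}\,\dd s.
\]
It remains valid on the two edges. The argument of the integrand lies in
$[-\pi/3,\pi/3]$, which proves (1). The integral also shows that
$I(z)=O(|z|^{-1/3})$ uniformly for $|z|\ge2$.

(2) The first two estimates follow from \eqref{gauss} and its derivative. For
the third, integrate $\dd\delta=-I\,\dd z/z=\Lambda\,\dd a/z$.

(3) By (1), $\re\delta$ is strictly decreasing along each edge. It vanishes at
$z=1$, and by (2) it is at most $-|a|$ on the edges near $z=1$. This gives the
estimate on the edges of $[1,\rho]$ for every $\rho$. Along the circle
$|z|=\rho$, the function $\re\delta$ varies by $O(\rho^{-1/3})$. For $\rho\ge2$
it is therefore at most $\re\delta(2+i0)+O(\rho^{-1/3})$ on the circle, and
this is negative when $\rho$ is large.
\end{proof}

\subsection{Moving the contour}

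\begin{proof}[Proof of Proposition~\ref{coef}]
Cauchy's formula, written in the variable $z$, gives
\[
 e^{-t_0d}\,[G]_{x^d}=\frac1{2\pi i}\oint e^{d\delta}\,G\,I\,\frac{\dd z}z,
\]
where the integral is over a small circle around $z=0$. By Lemma~\ref{slit}(1)
the integrand is holomorphic on $\Omega\setminus\{0\}$ and extends to the
edges. Put
\[
 r_0:=\frac1{d\log d},\qquad r_1:=\frac{(\log d)^2}d.
\]
We expand the circle to the keyhole contour made of the circle $|z|=\rho$, the
two edges of the cut, and the circle $|a|=r_0$. By Lemma~\ref{slit}(3), the
part with $|a|\ge r_1$ contributes $O(d^{k+1}e^{-c(\log d)^2})$. This is
smaller than every negative power of $d$.

Let $\cH'$ be the path in the $a$-plane which runs from $-r_1$ to $-r_0$ on the
lower edge, counterclockwise around $|a|=r_0$, and back to $-r_1$ on the upper
edge. The remaining part of the keyhole is $\cH'$ with the opposite
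orientation. As $I\,\dd z=-\Lambda\,\dd a$, its contribution is
\begin{equation}\label{local}
 \frac1{2\pi i}\int_{\cH'}e^{d\delta}\,G\,\Lambda\,\frac{\dd a}z.
\end{equation}

On $\cH'$ the function $e^{d\hd}$ is bounded uniformly in $d$, and
$d(\delta-\hd)=O(d^{-1}(\log d)^5)$ by Lemma~\ref{slit}(2). The other two
estimates of that lemma show that the integrand of \eqref{local} differs from
$e^{d\hd}\widehat G\hL$ by $O(d^{k-1}(\log d)^C)$, for some constant $C$. The
length of $\cH'$ is $O(r_1)$. Hence \eqref{local} equals
\begin{equation}\label{local2}
 \frac1{2\pi i}\int_{\cH'}e^{d\hd}\,\widehat G\,\hL\,\dd a+O(d^{k-2+\ve}).
\end{equation}
On the edges of $[-2\pi/3,0]$ we have $\re\hd\le-|a|$. So we may extend $\cH'$
to $\cH$ with a negligible error. This proves \eqref{coef1}.

To prove \eqref{coef2}, substitute $v=d\lambda_da$ in \eqref{local2}. Uniformly
on $\cH'$ we have $\log(1/a)\sim\log d$, and therefore
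\[
 \hL=\lambda_d(1+o(1)),\qquad \hU=o(1),\qquad d\hd=v(1+o(1)).
\]
The circle becomes $|v|=3/(2\pi)$. On the edges $|e^{d\hd}|\le e^{-|v|/2}$ for
large $d$. The claim now follows from dominated convergence and Hankel's
formula $\frac1{2\pi i}\int e^vv^{-k}\,\dd v=1/(k-1)!$.
\end{proof}

\begin{Lemma}\label{deriv}
If $G\in\cR_{n,k}$, then $\theta G\in\cR_{n+1,k+1}$, and
\[
 \lc(\theta G)=k\lc(G),\qquad \widehat{\theta G}=\hth\,\widehat G.
\]
\end{Lemma}

\begin{proof}
We have $\theta=(a\Lambda)^{-1}\Delta\vartheta$,
$\Delta\vartheta\Lambda=U\Lambda$ and $\Delta\vartheta a=-za$. With
\eqref{riccati} this gives, for $G=\Lambda^{-n}a^{-k}P$,
\[
 \theta G=\Lambda^{-n-1}a^{-k-1}\Big(kzP-nUP-z\Delta\,\partial_\Delta P
 +\big(\tfrac29z\Delta-U^2\big)\partial_UP\Big).
\]
At $\Delta=0$ the bracket is $kP-nUP-U^2\partial_UP$. The same expression
results from $\hth\widehat G$, because $-a\,\dd\hL/\dd a=\hU\hL$ and
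$-a\,\dd\hU/\dd a=-\hU^2$.
\end{proof}

\section{Comparison with the Gromov--Witten potential}\label{sec:compare}

We now find the leading coefficients of both families of potentials.

\begin{Proposition}\label{leading}
Let $g,n\ge0$ with $2g-2+n>0$. Then $\theta^nF_g$ and $\theta^nW_g$ lie in
$\cR_{n,2g-2+n}$, and
\[
 \lc(\theta^nF_g)=(2g-3+n)!\,f_g,\qquad
 \lc(\theta^nW_g)=-(2g-3+n)!\,\beta_g.
\]
\end{Proposition}

The proof needs the behaviour at the conifold point of the quasimodular forms
in Theorem~\ref{locrel}.

\begin{Lemma}\label{cusp}
For $0<z<1$ we have $0<\tilde q<1$. If $\phi$ is a quasimodular form of weight
$2m$ for $SL_2(\mathbb Z)$, then
\[
 \lim_{z\uparrow1}\,(3/\Lambda)^{2m}\,\phi(\tilde q)=(-1)^m\phi(0).
\]
\end{Lemma}

\begin{proof}
Put $\eta:=2\pi\sqrt3\,I(1-z)/I(z)$, which is positive for $0<z<1$. We first
show that $\tilde q=e^{-\eta}$. By \eqref{low},
$\vartheta\log\tilde q=3/(\Delta I^2)$. The functions $I(z)$ and $I(1-z)$ solve
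the same hypergeometric equation. By Abel's formula for the Wronskian,
$\vartheta\eta$ is thus a constant multiple of $1/(\Delta I^2)$. As
$z\downarrow0$, both $\log\tilde q$ and $-\eta$ equal $3\log(z/27)+o(1)$, the
second by \eqref{gauss}. So they coincide.

As $z\uparrow1$ we have $\eta\sim6\pi/\Lambda\to0$. The transformation laws of
the Eisenstein series $E_2,E_4,E_6$, normalized to have constant term $1$, give
$(\eta/2\pi i)^lE_l(e^{-\eta})\to1$ for $l=2,4,6$. Since $\phi$ is a weighted
homogeneous polynomial in these series, $(\eta/2\pi i)^{2m}\phi(e^{-\eta})$
tends to $\phi(0)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{leading}]
Formula \eqref{low} can be written as
\begin{equation}\label{low2}
 \theta^3W_0=-\frac1{a\Lambda^3},\qquad
 \theta F_1=\frac{2z-1-6U}{12a\Lambda},\qquad
 \theta W_1=\frac1{24a\Lambda}.
\end{equation}
For $g\ge2$, Theorem~\ref{finite} says that $F_g,W_g\in\cR_{0,2g-2}$, and
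Theorem~\ref{gap} says that
\[
 \lc(F_g)=\frac{B_{2g}}{2g(2g-2)}=(2g-3)!\,f_g.
\]
Lemma~\ref{deriv} now gives all the assertions about $F_g$. It also shows that
$\theta^nW_g\in\cR_{n,2g-2+n}$ and
\[
 \lc(\theta^nW_g)=(2g-3+n)!\,w_g,
\]
where $w_g$ does not depend on $n$. By \eqref{low2}, $w_0=-1$ and $w_1=1/24$.
We have to prove that $w_g=-\beta_g$.

Let $g\ge2$. The identity of Theorem~\ref{locrel} holds near $z=0$. All its
terms are real analytic on $0<z<1$ by Lemma~\ref{cusp}, so it holds on that
interval. We multiply it by $a^{2g-2}$ and let $z\uparrow1$. Then
$\Delta,U\to0$, and the additive constant disappears.

In a term of the sum we have $\sum(2g_j+k_j)=2g-2$ and $\sum(k_j+2)=2m$, where
$m=h-1+n$. So $a^{2g-2}$ times this term is
\[
 \frac{(-1)^m}{n!}\,\Big(\frac3\Lambda\Big)^{2m}E_{h,\mathbf k}(\tilde q)
 \prod_{j=1}^n\Lambda^{k_j+2}a^{2g_j+k_j}\,\theta^{k_j+2}W_{g_j}.
\]
By Lemma~\ref{cusp} it tends to
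\[
 \frac1{n!}\,E_{h,\mathbf k}(0)\prod_{j=1}^n(2g_j+k_j-1)!\,w_{g_j}.
\]
By \eqref{Ezero} this limit vanishes for $n\ge2$, and it equals
$(2g-3)!\,\beta_hw_{g-h}$ for $n=1$. After division by $(2g-3)!$ we obtain
\[
 f_g=\sum_{h=0}^g\beta_h\,w_{g-h}.
\]
This relation also holds for $g=0$ and $g=1$, where it reads $-1=-1$ and
$\frac1{12}=\frac1{24}+\frac1{24}$. By \eqref{fbeta} we conclude that
$-\beta(u)^2=\beta(u)\sum_gw_gu^{2g}$, that is, $w_g=-\beta_g$.
\end{proof}

\begin{Remark}
The explicit genus $2$ formula of \cite{BFGW} has the form
$W_2=\Delta^{-2}\big(\frac U{384}-\frac7{1920}+O(\Delta)\big)$. This gives
$w_2=-7/5760$, in agreement with the proposition.
\end{Remark}

\section{The limit law}\label{sec:limit}

Put
\[
 s_d:=\frac{d\lambda_d}{2\pi}=\frac{3d\log d}{4\pi^2}.
\]
For $d\ge2$ let $\mu_d$ be the probability measure on $\R$ which gives the mass
$b_{2j}(M_d)/e(M_d)$ to the point $(j-c_d)/s_d$.

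\begin{Theorem}\label{main1}
The following hold as $d\to\infty$.

\textup{(1)} $\displaystyle e(M_d)\sim\frac{4\pi^2}9\,
\frac{e^{t_0d}}{d^3(\log d)^2}$.

\textup{(2)} The measures $\mu_d$ converge, weakly and with all moments, to the
logistic distribution
\[
 \frac{\dd y}{4\cosh^2(y/2)}.
\]

\textup{(3)} If $j_d$ are integers such that $(j_d-c_d)/s_d$ tends to a real
number $y\ne0$, then
\[
 b_{2j_d}(M_d)\sim\frac{4\pi^4}{27}\,
 \frac{e^{t_0d}}{d^4(\log d)^3\cosh^2(y/2)}.
\]
\end{Theorem}

\begin{Theorem}\label{growth}
For every $g\ge0$, as $d\to\infty$,
\[
 N_{g,d}\sim n_{g,d}\sim(-1)^d\,\frac{(2g-1)B_{2g}}{(2g)!}
 \Big(\frac{3\log d}{2\pi}\Big)^{2g-2}d^{2g-3}\,e^{t_0d}.
\]
\end{Theorem}

\begin{proof}[Proof of Theorem~\ref{main1}]
We apply \eqref{coef2} to $\theta^3W_g\in\cR_{3,2g+1}$. By
Proposition~\ref{leading} this gives
\begin{equation}\label{Wcoef}
 [W_g]_{x^d}\sim-\beta_g\,\lambda_d^{2g-2}d^{2g-3}e^{t_0d}.
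\end{equation}

Next we remove the multiple covers. Let $\tilde p_{g,d}$ be the coefficient of
$\hbar^{2g}$ in $\frac{\hbar/2}{\sin(\hbar/2)}\,p_d(\hbar)$. By \eqref{defW},
\[
 [W_g]_{Q^d}=\sum_{k\mid d}k^{2g-3}(-1)^{d/k-1}\,\tilde p_{g,d/k}.
\]
Writing $\mu(k)$ for the M\"obius function, we get
\[
 (-1)^{d-1}\tilde p_{g,d}=\sum_{k\mid d}\mu(k)\,k^{2g-3}\,[W_g]_{Q^{d/k}}.
\]
By \eqref{Wcoef} the terms with $k\ge2$ contribute $O(d^Ce^{t_0d/2})$ for some
$C$. Moreover $p_{g,d}-\tilde p_{g,d}$ is a linear combination of the
$\tilde p_{h,d}$ with $h<g$, whose coefficients do not depend on $d$. Since
$Q=-x$, we obtain
\begin{equation}\label{pW}
 p_{g,d}=-[W_g]_{x^d}+O(d^{2g-5+\ve}e^{t_0d}).
\end{equation}
Hence $p_{g,d}\sim\beta_g\lambda_d^{2g-2}d^{2g-3}e^{t_0d}$. The case $g=0$
is (1).

The odd moments of $\mu_d$ vanish. By \eqref{moment} the even moments satisfy
\[
 \int y^{2g}\,\dd\mu_d=\frac{(-1)^g(2g)!\,p_{g,d}}{s_d^{2g}\,p_{0,d}}
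 \longrightarrow(-1)^g(2g)!\,(2\pi)^{2g}\beta_g.
\]
These are the moments of the logistic distribution, whose characteristic
function is $\pi u/\sinh(\pi u)=\beta(2\pi u)$. That distribution has
exponential tails, so it is determined by its moments. This proves (2).

For (3) we may assume that $y>0$, by Poincar\'e duality. By the hard Lefschetz
theorem, $b_{2j}(M_d)$ is nonincreasing in $j$ for $j\ge c_d$. Fix $0<\ve<y$.
For large $d$, the number $b_{2j_d}(M_d)$ lies between the averages of
$b_{2j}(M_d)$ over the two ranges $j_d\le j\le j_d+\ve s_d$ and
$j_d-\ve s_d\le j\le j_d$. By (2), every limit point of
$s_d\,b_{2j_d}(M_d)/e(M_d)$ therefore lies between the averages of the logistic
density over $[y,y+\ve]$ and over $[y-\ve,y]$. Letting $\ve\to0$ we find
\[
 b_{2j_d}(M_d)\sim\frac{e(M_d)}{4s_d\cosh^2(y/2)}.
\]
Together with (1) this is (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{growth}]
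The formula for $N_{g,d}=(-1)^d[F_g]_{x^d}$ follows from \eqref{coef2} and
Proposition~\ref{leading}, applied to $\theta^3F_g$. Let $\widetilde N_{g,d}$
be the coefficient of $\hbar^{2g-2}$ in
$\sum_hn_{h,d}(2\sin\frac\hbar2)^{2h-2}$. By \eqref{GV},
$N_{g,d}=\sum_{k\mid d}k^{2g-3}\widetilde N_{g,d/k}$. M\"obius inversion gives
$\widetilde N_{g,d}\sim N_{g,d}$ as above. Finally
$n_{g,d}-\widetilde N_{g,d}$ is a fixed linear combination of the
$\widetilde N_{h,d}$ with $h<g$, and these are of smaller order.
\end{proof}

\begin{Remark}
(1) By \cite{MS}, the intersection Betti numbers of the moduli space of
semistable sheaves with Hilbert polynomial $dm+\chi$ do not depend on $\chi$.
So Theorems~\ref{main1} and~\ref{main2} hold for them as well.

(2) Theorem~\ref{main1}(3) does not cover $y=0$. There the argument gives only
the corresponding asymptotic lower bound.
\end{Remark}

\section{Explicit formulas in terms of the Gamma function}\label{sec:gamma}

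We now keep all the logarithmic corrections. Put $\kappa:=27\sqrt3/(2\pi)$, and
define $\psi_g\in\Q[\sigma^{-1}]$ by
\begin{equation}\label{psi}
 \sum_{g\ge0}\psi_g(\sigma)\,\nu^{2g}:=
 \exp\Big(-\sum_{g\ge1}(2g-2)!\,\beta_g\,\frac{\nu^{2g}}{\sigma^{2g-1}}\Big).
\end{equation}
For example $\psi_0=1$, $\psi_1=\frac1{24\sigma}$ and
$\psi_2=\frac1{1152\sigma^2}-\frac7{2880\sigma^3}$. Let $\cH_d$ be a path in
the $\sigma$-plane, cut along the negative real axis, which starts at $-d$ on
the lower edge, passes counterclockwise around $0$, and ends at $-d$ on the
upper edge.

\begin{Theorem}\label{main2}
For every $g\ge0$ and $\ve>0$,
\[
 p_{g,d}=-\frac{4\pi^2e^{t_0d}}{9d^3}\Big(\frac{3d}{2\pi}\Big)^{2g}
 \bigg(\frac1{2\pi i}\int_{\cH_d}\Big(\frac{e\kappa d}\sigma\Big)^{\sigma}
 \psi_g(\sigma)\,\dd\sigma+O(d^{-1+\ve})\bigg).
\]
\end{Theorem}

By \eqref{Wcoef} and \eqref{pW} the expression in the large parentheses has the
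exact order $(\log d)^{2g-2}$. So the relative error is also $O(d^{-1+\ve})$.

The first step is to compute the models of the potentials. Put
\[
 \Phi(a):=-\frac{\hbar^2}{24}\log a-\sum_{g\ge2}(2g-3)!\,\beta_g\,
 \frac{\hbar^{2g}}{a^{2g-2}},
\]
so that $\Phi'(a)=\sum_{g\ge1}(2g-2)!\,\beta_g\,\hbar^{2g}a^{1-2g}$. From now
on $\hbar$ is a formal variable. A function of $a+O(\hbar^2)$ is defined by its
Taylor expansion at $a$.

\begin{Lemma}\label{legendre}
There is a series $\alpha\in a+\hbar^2\,\R[a^{\pm1},\hU][[\hbar^2]]$ such that
\[
 \hd(a)=\hd(\alpha)-\frac3{2\pi}\Phi'(\alpha),\qquad
 \sum_{g\ge0}\hbar^{2g}\,\widehat{\theta^3W_g}=-\frac{2\pi}3\,\hth^{\,2}\alpha.
\]
\end{Lemma}

\begin{proof}
Write $u$ for $\hU$. As $a$ and $u$ are algebraically independent, we may treat
them as independent variables. The total derivative with respect to $a$ is then
\[
 \nabla=\partial_a+\frac{u^2}a\,\partial_u.
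\]
Put $V:=-\frac{\hbar^2}{24}\log a+\sum_{g\ge2}\hbar^{2g}\,\widehat{W_g}$. By
Lemma~\ref{deriv} and \eqref{low2},
\begin{equation}\label{thetaV}
 \sum_{g\ge1}\hbar^{2g}\,\widehat{\theta W_g}=-\hL^{-1}\nabla V.
\end{equation}
Since $3I^2=\Lambda^2$, both sides of \eqref{HAE} lie in $\cR_{0,2g-2}$. Taking
models and using Proposition~\ref{leading}, we get
\begin{equation}\label{HJ}
 \partial_uV=\tfrac12(\nabla V)^2,\qquad V|_{u=0}=\Phi(a).
\end{equation}
As $V=O(\hbar^2)$, these two conditions determine its coefficients recursively.

We construct a solution of \eqref{HJ}. Let $C(a,y)$ be the power series in $y$
with $C=O(y^3)$ and $\partial_y^3C=1/(a+y)$. It satisfies
\[
 \partial_aC=\partial_yC-\frac{y^2}{2a}.
\]
The equation
\begin{equation}\label{crit}
 y=u\,\big(\partial_yC(a,y)+\Phi'(a+y)\big)
\end{equation}
has a unique solution $y\in\hbar^2u\,\R[a^{\pm1},u][[\hbar^2]]$, found by
iteration. With this $y$ put
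\[
 \widetilde V:=-\frac{y^2}{2u}+C(a,y)+\Phi(a+y).
\]
By \eqref{crit} the right-hand side is stationary in $y$. We may therefore
differentiate it as if $y$ were constant, and we find
\[
 \partial_u\widetilde V=\frac{y^2}{2u^2},\qquad
 \nabla\widetilde V=\partial_aC+\Phi'(a+y)+\frac{y^2}{2a}=\frac yu.
\]
As $y$ is divisible by $u$, we also have $\widetilde V|_{u=0}=\Phi(a)$. Thus
$\widetilde V$ solves \eqref{HJ}, and $V=\widetilde V$. In particular the
series \eqref{thetaV} equals $-y/(u\hL)=-\frac{2\pi}3y$.

Put $\alpha:=a+y$. A direct computation gives
$-\frac{2\pi}3\hth^{\,2}a=-1/(a\hL^3)$, which is the model of $\theta^3W_0$.
Together with Lemma~\ref{deriv} this proves the second formula. The first two
derivatives of $\frac{2\pi}3\hd$ are $1/u$ and $-1/a$. Taylor's formula and
\eqref{crit} then give
\[
 \frac{2\pi}3\big(\hd(a+y)-\hd(a)\big)=\frac yu-\partial_yC(a,y)=\Phi'(a+y),
\]
which is the first formula.
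\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
For two series in $\hbar$ depending on $d$, we write $\equiv$ if each
coefficient of their difference is exponentially small in $d$. At the endpoints
of $\cH$ we have $\re\hd<0$, so all boundary terms below are of this kind.
Lemma~\ref{legendre} and an integration by parts give
\[
 \sum_{g\ge0}\hbar^{2g}\int_{\cH}e^{d\hd}\,\widehat{\theta^3W_g}\,\dd\hd
 \equiv\frac{2\pi d}3\int_{\cH}e^{d\hd(a)}\,\dd\alpha
 =\frac{2\pi d}3\int_{\cH}K(\alpha)\,\dd\alpha,
\]
where $K(a):=\exp\big(d\hd(a)-\frac{3d}{2\pi}\Phi'(a)\big)$. The form
\[
 K(\alpha)\,\dd\alpha-K(a)\,\dd a
 =\dd\sum_{m\ge1}\frac{(\alpha-a)^m}{m!}\,K^{(m-1)}(a)
\]
is exact, and the sum is finite at each order in $\hbar$. Hence
$\int_{\cH}K(\alpha)\,\dd\alpha\equiv\int_{\cH}K(a)\,\dd a$.

Now put $\sigma=\frac{3d}{2\pi}a$ and $\nu=\frac{3d}{2\pi}\hbar$. Then $\cH$
becomes $\cH_d$, and by \eqref{psi}
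\[
 K(a)=\Big(\frac{e\kappa d}\sigma\Big)^\sigma
 \sum_{g\ge0}\psi_g(\sigma)\,\nu^{2g}.
\]
We apply \eqref{coef1} to $\theta^3W_g$, with $k=2g+1$, and obtain
\begin{multline*}
 d^3e^{-t_0d}\,[W_g]_{x^d}\\
 =\frac{4\pi^2}9\Big(\frac{3d}{2\pi}\Big)^{2g}
 \frac1{2\pi i}\int_{\cH_d}\Big(\frac{e\kappa d}\sigma\Big)^\sigma
 \psi_g(\sigma)\,\dd\sigma+O(d^{2g-1+\ve}).
\end{multline*}
The theorem follows from this and \eqref{pW}.
\end{proof}

\begin{Remark}
(1) For $g=0$ the path can be collapsed onto the cut, and the theorem becomes
\[
 e(M_d)=\frac{4\pi e^{t_0d}}{9d^3}\bigg(\int_0^d
 \Big(\frac v{e\kappa d}\Big)^v\sin(\pi v)\,\dd v+O(d^{-1+\ve})\bigg).
\]
For $d=6$ the main term is about $1.71\cdot10^4$, while $e(M_6)=17064$. The
main terms for $g=0$ and $g=1$ give about $35.2$ for the variance
$-2p_{1,6}/p_{0,6}$. The Betti numbers computed in \cite{CC} give $35.1$.

(2) The exponent in \eqref{psi} comes from the Stirling series of
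$\log\Gamma(\frac12+\sigma/\nu)$. Thus the main terms of Theorem~\ref{main2}
are obtained by expanding the integrand of
\[
 -\frac{4\pi^2e^{t_0d}}{9d^3}\cdot\frac1{2\pi i}\int_{\cH_d}
 \Big(\frac{\kappa d}\nu\Big)^\sigma
 \bigg(\frac{\sqrt{2\pi}}{\Gamma(\frac12+\frac\sigma\nu)}\bigg)^{\nu}\dd\sigma,
 \qquad\nu=\frac{3d\hbar}{2\pi},
\]
formally in $\nu$. We make no claim about fixed nonzero $\nu$. Note however
that the integrand is entire when $\nu$ is a positive integer, so that the
integral then vanishes. This matches the divisibility of the Poincar\'e
polynomial of $M_d$ by that of $\PP^{3d-1}$, conjectured in \cite{CGKT}; see
also \cite{Zh}.
\end{Remark}

\end{document}
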